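\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{corr}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\newtheorem{cons}[equation]{Construction}
\newtheorem{nota}[equation]{Notation}
\newtheorem*{outl}{Outline}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}

\newcommand{\sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\cell}[1]{/\!/_{#1}\,}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}

\title[Quotients of $E_2$-rings and the mod $4$ Moore spectrum]{Square roots of zero, quotients of $E_2$-rings and the mod $4$ Moore spectrum}
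\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mod $4$ Moore spectrum is an $E_1$-ring. This was the last undecided case of the problem of determining which Moore spectra $\sph/n$ are $E_1$-rings: they are those for which $p^2$ divides $n$ whenever the prime $p$ does. More generally, for every $E_2$-ring $R$, every class $v\in\pi_*R$ of even degree and every $q\geq2$, we make the cofiber $R/v^q$ into an $E_1$ $R$-algebra. For $q=2$, the proof treats the universal example as the adjunction of a square root of zero to a smaller $E_2$-ring, and uses the resulting splitting by weight to show that all obstructions vanish.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an $E_2$-ring and let $v\in\pi_*R$ be a class of even degree. For $q\geq1$, write $R/v^q$ for the cofiber of multiplication by $v^q$. The question studied in this paper is whether $R\to R/v^q$ is the unit map of an $E_1$ $R$-algebra. This is so when $\pi_*R$ is concentrated in even degrees \cite{Ang,HW}, but not in general, and the basic examples are the Moore spectra $\sph/p^q$.

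The spectrum $\sph/2$ has no unital multiplication \cite{AT}, and for an odd prime $p$ the spectrum $\sph/p$ has an $A_{p-1}$-structure but no $A_p$-structure, see \cite[Section~3]{Ang}. Mahowald conjectured that no Moore spectrum $\sph/p^q$ is an $E_1$-ring, see \cite{Bha}. Burklund \cite{Bur} disproved this by constructing $E_1$-structures on $\sph/p^q$ for $p$ odd and $q\geq2$, and on $\sph/2^q$ for $q\geq3$. He also showed that $R/v^q$ is an $E_1$-algebra for all $q\geq2$, provided that $R/v$ has a unital multiplication. Neither result applies to $\sph/4$, and this case was left open. Bhattacharya \cite{Bha} constructed an $A_4$-structure on $\sph/4$, and the best result that we know of is the $A_5$-structure of Willumsgaard \cite{Wil}.

We show that no hypothesis on $R/v$ is needed.

\begin{theo}[Theorem \ref{theo main}]\label{intro main}
Let $R$ be an $E_2$-ring, let $v\in\pi_*R$ have even degree and let $q\geq2$. Then $R/v^q$ admits the structure of an $E_1$ $R$-algebra whose unit is the quotient map. In particular, $\sph/4$ is an $E_1$-ring.
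\end{theo}

The main case is $q=2$, and its proof has a parallel in the work of Ausoni, Bay{\i}nd{\i}r and Moulinos \cite{ABM} on root adjunction. They construct an extension $A\to A(\sqrt[m]{a})$ by base change from a map of graded $E_2$-rings. The extension is then graded by $\Z/m$, with $A$ as its piece of weight zero, and this allows them to split invariants of $A$ off those of $A(\sqrt[m]{a})$. We use a splitting of the same kind on an algebra that is still under construction.

Let $F$ be the free $E_2$-ring on a class $v$ of degree $0$, graded by giving $v$ weight $1$. The braiding of $v$ with itself is a class $\zeta$ of degree $1$ and weight $2$. The free $E_2$-ring $G$ on $\zeta$ lives in even weights, and classical homology computations give an equivalence of $G$-modules
\[
F/v^2\simeq G\oplus vG .
\]
Additively, then, $F/v^2$ is obtained from $G$ by adjoining a square root of zero, and $G$ is its piece of weight zero modulo $2$. We build $F/v^2$ by attaching $F$-algebra cells, and we construct at the same time a $G$-algebra map from each stage to $G$ that sends the root $v$ to zero. The obstruction to attaching the next cell lies in an even weight. It vanishes because the map to $G$ is a retraction there. The obstruction to extending the map to $G$ lies in an odd weight, where $G$ is zero.

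For $q\geq4$ the obstruction groups over $F$ vanish. For $q=3$ three of them are non-zero, and we show that the obstructions vanish by mapping to an explicit differential graded algebra. Here are two applications.

\subsection*{Moore spectra}
Theorem \ref{intro main} and the classical negative results for $\sph/p$ decide the question for every Moore spectrum $\sph/n$.

\begin{theo}[Theorem \ref{theo moore} and Proposition \ref{prop module}]
For $n\geq2$, the spectrum $\sph/n$ admits an $E_1$-ring structure if and only if $p^2\mid n$ for every prime $p\mid n$. Moreover, $\sph/2$ is a module over the $E_1$-ring $\sph/4$ of Theorem \ref{intro main}.
\end{theo}

The new cases of the first statement are those with $n\equiv4\pmod 8$. No multiplication on $\sph/4$ is homotopy commutative \cite{Oka}, so its $E_1$-structure cannot be refined to an $E_2$-structure.

\subsection*{Roots up to nilpotents}
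The root adjunction of \cite{ABM} requires a hypothesis on the class $a$, which holds for instance in $E_2$-rings with even homotopy. If the equation $z^m=a$ is only imposed up to an element of square zero, the hypothesis can be dropped.

\begin{corr}[Corollary \ref{corr roots}]
Let $R$ be an $E_2$-ring and let $a\in\pi_{mk}R$, where $m>0$ and $k\geq0$ is even. There is an $E_1$ $R$-algebra with homotopy ring $\pi_*(R)[z]/(z^m-a)^2$.
\end{corr}

\begin{rema}
Burklund \cite{Bur} also constructs $E_n$-structures for $n>1$, and arranges his quotients in towers of algebras. We do not address these refinements, nor classes of odd degree.
\end{rema}

\begin{outl}
Section \ref{sect recollections} collects facts on cell attachments and bar constructions. In Section \ref{sect free} we compare the graded $E_2$-rings $F$ and $G$. Section \ref{sect squares} constructs the $F$-algebra $F/v^2$. Section \ref{sect higher} treats $F/v^q$ for $q\geq3$, and is not needed for $\sph/4$. The results stated above are deduced in Section \ref{sect applications}.
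\end{outl}

\begin{nota}
\begin{enumerate}
\item Our reference for higher algebra is \cite{HA}. We write $\ot$ for the smash product, and we identify a discrete ring with its Eilenberg--Mac\,Lane spectrum.
\item For an $E_2$-ring $K$, a $K$-module is a right module. These form a monoidal $\infty$-category, whose $E_1$-algebras we call $K$-algebras. Along a map of $E_2$-rings, extension of scalars is monoidal and restriction is lax monoidal, so both preserve algebras \cite[Sections 4.8.5 and 7.1.2]{HA}. The free $K$-algebra on a $K$-module $V$ is $T_K(V)=\bigoplus_{s\geq0}V^{\ot_Ks}$.
\end{enumerate}
\end{nota}

\section{Recollections on graded algebras and cells}\label{sect recollections}

A graded spectrum is a functor from the discrete set $\Z$ to spectra, and graded spectra are symmetric monoidal under Day convolution. We call $M_w$ the piece of \emph{weight} $w$ of $M$, and we write $M(w)$ for $M$ with all weights raised by $w$. An ungraded spectrum is placed in weight $0$. Until Section \ref{sect applications}, all rings and modules are graded. The material of this section is standard; see \cite{GKRW} for a general account.

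\subsection{Connected algebras}
We call $M$ \emph{bounded} if it vanishes in negative weights and each $M_w$ is bounded below. An algebra $X$ is \emph{connected} if it is bounded and the unit $\sph\to X_0$ is an equivalence. On non-negatively graded spectra, discarding the weights above a given one is a localization compatible with the tensor product, so it can be applied to algebras and modules. In particular, a connected $E_2$-ring $K$ has a canonical $E_2$-map $K\to\sph\to\Z$. For a $K$-module or a $K$-algebra $M$, we put
\[
\overline M=M\ot_K\Z .
\]

Let $I$ be the part of $K$ of positive weight. For bounded modules $M$ and $N$, the skeletal filtration of the bar construction for $M\ot_KN$ has quotients $\Sigma^sM\ot I^{\ot s}\ot N$, and it is finite in each weight. Thus $M\ot_KN$ is bounded. If $M$ vanishes in weights $<w$, then so does $M\ot_KN$, and its piece of weight $w$ is $M_w\ot N_0$. Together with the Hurewicz theorem, this gives the following.

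\begin{lemm}\label{lemm hurewicz}
Let $K$ be a connected $E_2$-ring and let $M$ be a bounded $K$-module that vanishes in weights $<w$. Then $\overline M$ vanishes in weights $<w$ and $\overline M_w\simeq M_w\ot\Z$. In particular, $\overline M_w\simeq0$ implies $M_w\simeq0$. \qed
\end{lemm}

For a non-negatively graded $\Z$-algebra $\Lambda$ with $\Lambda_0\simeq\Z$, let $B(\Lambda)=\Z\ot_\Lambda\Z$. For a connected $K$-algebra $X$, let
\[
B^K(X)=B(X\ot_K\Z).
\]

\begin{lemm}\label{lemm bar}
Let $f\colon\Lambda\to\Lambda'$ be a map of $\Z$-algebras as above that is an equivalence in weights $<w$, where $w\geq1$. Then $\cofib(Bf)_w\simeq\Sigma\cofib(f)_w$.
\end{lemm}
\begin{proof}
The skeletal filtration of $B(\Lambda)$ has quotients $\Sigma^sI^{\ot_\Z s}$, where $I$ is now the part of $\Lambda$ of positive weight. For $s\neq1$, the piece of weight $w$ of this quotient involves only the pieces of $\Lambda$ of weight $<w$. For $s=1$, it is $\Sigma\Lambda_w$.
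\end{proof}

\subsection{Attaching cells}
We fix a connected $E_2$-ring $K$.

\begin{cons}
Let $X$ be a connected $K$-algebra, let $w\geq1$, and let $\alpha\colon W\to X_w$ be a map from a bounded below spectrum. We define $X\cell K\alpha$ as the pushout of $K$-algebras
\[
X\xleftarrow{\ \alpha\ }T_K\big(W(w)\ot K\big)\xrightarrow{\ 0\ }K .
\]
To extend a map of $K$-algebras $g\colon X\to Y$ over $X\cell K\alpha$ is the same as to give a nullhomotopy of $g_w\circ\alpha$.
\end{cons}

\begin{lemm}\label{lemm cell}
The $K$-algebra $X'=X\cell K\alpha$ is connected and has the following properties.
\begin{enumerate}
\item The map $X\to X'$ is an equivalence in weights $<w$, and the canonical nullhomotopy of $\alpha$ in $X'$ induces an equivalence $\cofib(\alpha)\simeq X'_w$.
\item If $q$ divides $w$ and $\overline X$ is concentrated in weights divisible by $q$, then so is $\overline{X'}$.
\item The cofiber of $B^K(X)\to B^K(X')$ is concentrated in weight $w$.
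\end{enumerate}
\end{lemm}
\begin{proof}
Form the pushout in algebras with an increasing filtration, placing $X$ in filtration $0$ and $W$ in filtration $1$. The map $\alpha$ is zero on associated graded objects. Hence the associated graded of $X'$ is the coproduct of $X$ and $T_K(V)$, where $V=\Sigma W(w)\ot K$. Its $s$th piece is
\[
X\ot_K(V\ot_KX)^{\ot_Ks},
\]
which is bounded and vanishes in weights $<sw$. For $s=1$, its piece of weight $w$ is $\Sigma W$. This shows that $X'$ is connected and proves (1). Applying $-\ot_K\Z$ to the same pieces proves (2).

The functor $-\ot_K\Z$ preserves free algebras and pushouts of algebras. The reduced bar construction of an augmented $\Z$-algebra is the suspension of its derived indecomposables \cite{BM}, \cite[Theorem 13.7]{GKRW}, so it preserves pushouts and takes $T_\Z(V)$ to $\Sigma V$. The cofiber in (3) is therefore $\Sigma^2W(w)\ot\Z$.
\end{proof}

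Conversely, the bar construction bounds the weights of the cells that are needed.

\begin{lemm}\label{lemm last cell}
Let $f\colon Y\to X$ be a map of connected $K$-algebras that is an equivalence in weights $<w$, where $w\geq1$. Assume that $B^K(Y)$ and $B^K(X)$ vanish in weights $>w$. Then $f$ extends to an equivalence $Y\cell K\beta\simeq X$, where $\beta\colon\fib(f_w)\to Y_w$ is the canonical map.
\end{lemm}
\begin{proof}
The canonical nullhomotopy of $f_w\circ\beta$ gives a map $g\colon Y\cell K\beta\to X$. By Lemma \ref{lemm cell}, it is an equivalence in weights $\leq w$, and $B^K$ of its source vanishes in weights $>w$. Suppose that $g$ is an equivalence in weights $<u$ for some $u>w$. Both bar constructions vanish in weight $u$, so $\cofib(\overline g)_u\simeq0$ by Lemma \ref{lemm bar}. Then $\cofib(g)_u\simeq0$ by Lemma \ref{lemm hurewicz}, and we conclude by induction on $u$.
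\end{proof}

\section{A pair of free $E_2$-rings in graded spectra}\label{sect free}

In this section, we introduce the two $E_2$-rings over which we work and compare the bar constructions taken over them.

\begin{cons}
Let $F$ be the free graded $E_2$-ring on $\sph(1)$, with generator $v\in\pi_0F_1$. Thus $F_w$ is the suspension spectrum of the space of unordered configurations of $w$ points in the plane, with a disjoint base point. In particular $F_2\simeq\Sigma^\infty_+S^1$, and the loop that exchanges two points defines a class $\zeta\in\pi_1F_2$ whose Hurewicz image generates $H_1(F_2;\Z)\cong\Z$. Let $G$ be the free graded $E_2$-ring on $\Sigma\sph(2)$, and let
\[
G\to F
\]
be the $E_2$-map classified by $\zeta$. We also write $\zeta$ for the generator of $G$.
\end{cons}

Both rings are connected, and their weight pieces are finite spectra. The ring $G$ vanishes in odd weights, and $G_{2k}$ is the $k$th extended power of $S^1$ for the little $2$-disks operad, which is $k$-connective. We let $F/v^q$ be the cofiber of the $F$-module map $F(q)\to F$ classified by $v^q$.

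The next statement is a reformulation of F.~Cohen's computation of the homology of braid groups and of $\Omega^2S^3$.

\begin{prop}\label{prop free}
The classes $v^i$ induce an equivalence of $G$-modules $\bigoplus_{i\geq0}G(i)\simeq F$. Consequently, $F$ is the free $G$-algebra on $v$, and for $q\geq1$ there is an equivalence of $G$-modules
\begin{equation}\label{eq splitting}
F/v^q\simeq\bigoplus_{0\leq i<q}G(i).
\end{equation}
\end{prop}
\begin{proof}
Since both sides of the first map are finite in each weight, it suffices to show that $\F_p[v]\ot H_*(G;\F_p)\to H_*(F;\F_p)$ is an isomorphism for every prime $p$. We use the description of the homology of free $E_2$-algebras in \cite[Part III]{CLM}. Let $\xi$ be the top operation, $\beta$ the Bockstein and $[-,-]$ the Browder bracket.

For $p=2$, we have
\[
H_*(F;\F_2)=\F_2[v,\xi v,\xi^2v,\dots],\qquad H_*(G;\F_2)=\F_2[\zeta,\xi\zeta,\xi^2\zeta,\dots].
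\]
The class $\zeta$ maps to $\xi v$, the only non-zero class in $H_1(F_2;\F_2)$, so $\xi^j\zeta$ maps to $\xi^{j+1}v$.

For $p$ odd, $H_*(G;\F_p)$ is the free graded commutative algebra on the classes $\xi^j\zeta$ for $j\geq0$ and $\beta\xi^j\zeta$ for $j\geq1$. The algebra $H_*(F;\F_p)$ is free graded commutative on $v$, the classes $\xi^j[v,v]$ for $j\geq0$ and the classes $\beta\xi^j[v,v]$ for $j\geq1$. Since $[v,v]$ spans $H_1(F_2;\F_p)$, the class $\zeta$ maps to a non-zero multiple of it. By naturality of the operations, the generators of $H_*(G;\F_p)$ map to non-zero multiples of the generators of $H_*(F;\F_p)$ other than $v$.

This proves the first claim. That equivalence underlies the $G$-algebra map $T_G(G(1))\to F$ classified by $v$, and it identifies $F(q)\to F$ with the inclusion of the summands with $i\geq q$.
\end{proof}

We regard every $F$-algebra as a $G$-algebra by restriction. Informally, the following proposition says that a cell of weight $w$ over $F$ contributes two cells over $G$, of weights $w$ and $w+1$. The second makes the first commute with $v$.

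\begin{prop}\label{prop change}
For a connected $F$-algebra $X$, there is a cofiber sequence
\[
\Sigma B^F(X)(1)\to B^G(X)\to B^F(X).
\]
In particular, if $B^F(X)$ vanishes in weights $>w$, then $B^G(X)$ vanishes in weights $>w+1$.
\end{prop}
\begin{proof}
We have $\pi_0G=\Z$ and $\pi_0F=\Z[v]$. Postnikov truncation therefore gives a commutative square of $E_2$-rings formed by $G\to F\to\Z[v]$ and $G\to\Z\to\Z[v]$. For an $F$-module $M$, this square induces a natural map
\[
M\ot_G\Z\to M\ot_F\Z[v],
\]
which is a map of $\Z$-algebras when $M$ is an $F$-algebra. It is an equivalence for $M=F$ by Proposition \ref{prop free}. Both sides preserve colimits and shifts, so it is an equivalence for all $M$.

Put $\Lambda=X\ot_F\Z[v]$. Then $B^G(X)\simeq B(\Lambda)$, and $\overline X=X\ot_F\Z$ is equivalent to $\Lambda\ot_{\Z[v]}\Z$. As a left $\Lambda$-module, $\overline X$ is thus the cofiber of a map $\Lambda(1)\to\Lambda$. It follows that the right $\overline X$-module $N=\Z\ot_\Lambda\overline X$ has $N_0\simeq\Z$ and $N_1\simeq\Sigma\Z$, and that it vanishes in all other weights. An $\overline X$-module concentrated in one weight is restricted along $\overline X\to\Z$. Hence truncation by weight gives a cofiber sequence of $\overline X$-modules
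\[
\Sigma\Z(1)\to N\to\Z .
\]
Now apply $-\ot_{\overline X}\Z$, and note that $N\ot_{\overline X}\Z\simeq\Z\ot_\Lambda\Z=B(\Lambda)$.
\end{proof}

\section{Quotients by squares}\label{sect squares}

We first set up the construction of $F/v^q$ by cell attachments, for any $q\geq2$. This is a graded form of the obstruction theories of \cite{Ang,Bur}. We then show that it can be carried out when $q=2$. From here on, $\overline M$ means $M\ot_F\Z$.

\subsection{Approximations to a quotient}

\begin{defi}\label{defi stage}
Let $r\geq1$. An \emph{$r$-stage} for $F/v^q$ is a connected $F$-algebra $X$, together with a map of $F$-modules $j\colon F/v^q\to X$ extending the unit, such that:
\begin{enumerate}
\item $j$ is an equivalence in weights $\leq qr$;
\item $\overline X$ is concentrated in weights divisible by $q$;
\item $B^F(X)$ vanishes in weights $>qr$.
\end{enumerate}
\end{defi}

By Lemma \ref{lemm cell}, the algebra $F\cell Fv^q$ is a $1$-stage, with $j$ given by the canonical nullhomotopy of $v^q$.

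\begin{lemm}\label{lemm stage}
Let $X$ be an $r$-stage and put $w=q(r+1)$.
\begin{enumerate}
\item The map $j$ is an equivalence in weights $<w$, and $\cofib(j_w)\simeq\Sigma^{2r}\sph$.
\item If $\alpha\colon W\to X_w$ is a map such that $(j_w,\alpha)\colon(F/v^q)_w\oplus W\to X_w$ is an equivalence, then $X\cell F\alpha$ is an $(r+1)$-stage.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $M=\cofib(j)$. Since $\overline{F/v^q}\simeq\Z\oplus\Sigma\Z(q)$, the module $\overline M$ is concentrated in weights divisible by $q$. By Lemma \ref{lemm hurewicz}, the lowest weight in which $M$ is non-zero must be divisible by $q$. It exceeds $qr$, so $M$ vanishes in weights $<w$. As $w>q$, we also get $M_w\ot\Z\simeq\overline M_w\simeq\overline X_w$.

Let $\overline X\to\Lambda$ be the map of algebras that discards the weights $\geq w$. By the above, the part of $\Lambda$ of positive weight is $\Sigma\Z(q)$. The skeletal filtration of $B(\Lambda)$ then has a single non-zero quotient in weight $w$, and $B(\Lambda)_w\simeq\Sigma^{2r+2}\Z$. On the other hand, $B(\overline X)_w\simeq0$. Lemma \ref{lemm bar} gives
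\[
\Sigma^{2r+2}\Z\simeq\Sigma\cofib(\overline X_w\to0)\simeq\Sigma^2M_w\ot\Z .
\]
Since $M_w$ is bounded below, $M_w\simeq\Sigma^{2r}\sph$. This proves (1). Part (2) follows from (1) and Lemma \ref{lemm cell}.
\end{proof}

We call a map $\alpha$ as in (2) a \emph{complement} for $X$.

\begin{rema}\label{rema colimit}
Suppose that, starting from $F\cell Fv^q$, we can attach complements indefinitely. Sequential colimits of algebras are computed in modules, so $j$ gives an equivalence from $F/v^q$ to the colimit of the stages. This makes $F/v^q$ an $F$-algebra whose unit is the quotient map.
\end{rema}

\subsection{Extending the retraction}
The following is the key step. Its conclusion concerns only the $G$-algebra structure, although the cell is attached over $F$.

\begin{prop}\label{prop extend}
Let $w\geq2$ be even, and let $X$ be a connected $F$-algebra such that $B^F(X)$ vanishes in weights $>w$. Let $\varepsilon\colon X\to G$ be a map of $G$-algebras, and let $\alpha\colon W\to X_w$ be a map from a bounded below spectrum such that $\varepsilon_w\circ\alpha$ is null. Then $\varepsilon$ extends to a map of $G$-algebras $X\cell F\alpha\to G$.
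\end{prop}
\begin{proof}
Put $X'=X\cell F\alpha$ and $Y=X\cell G\alpha$. A nullhomotopy of $\varepsilon_w\circ\alpha$ extends $\varepsilon$ to a map of $G$-algebras $Y\to G$. The canonical nullhomotopy of $\alpha$ in $X'$ gives a map of $G$-algebras $f\colon Y\to X'$ under $X$. By Lemma \ref{lemm cell}(1), applied over $G$ and over $F$, the map $f$ is an equivalence in weights $\leq w$.

By Lemma \ref{lemm cell}(3), $B^F(X')$ vanishes in weights $>w$. Proposition \ref{prop change} then shows that $B^G(X)$ and $B^G(X')$ vanish in weights $>w+1$. So does $B^G(Y)$, again by Lemma \ref{lemm cell}(3). We may therefore apply Lemma \ref{lemm last cell} to $f$, with $K=G$ and with $w+1$ in place of $w$. We obtain an equivalence of $G$-algebras under $Y$
\[
X'\simeq Y\cell G\beta,\qquad\text{where }\ \beta\colon\fib(f_{w+1})\to Y_{w+1}.
\]
Since $w+1$ is odd, $G_{w+1}\simeq0$. Hence $\beta$ becomes null in $G$, and $Y\to G$ extends over $X'$.
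\end{proof}

\begin{theo}\label{theo square}
The module $F/v^2$ admits the structure of an $F$-algebra whose unit is the quotient map, together with a map of $G$-algebras $\varepsilon\colon F/v^2\to G$.
\end{theo}
\begin{proof}
We construct, by induction on $r$, an $r$-stage $X$ for $F/v^2$ and a map of $G$-algebras $\varepsilon\colon X\to G$.

Since $F$ is the free $G$-algebra on $v$, there is a map of $G$-algebras $F\to G$ sending $v$ to $0$. It sends $v^2$ to $0$, and $B^F(F)=\Z$. By Proposition \ref{prop extend} with $w=2$, it extends over the $1$-stage $F\cell Fv^2$.

Now let $X$ be an $r$-stage equipped with $\varepsilon$, and put $w=2r+2$. Since $\varepsilon$ is a map of $G$-algebras and $j$ extends the unit, the composite
\[
G_w\longrightarrow(F/v^2)_w\xrightarrow{\ j_w\ }X_w\xrightarrow{\ \varepsilon_w\ }G_w
\]
is the identity. The first map is an equivalence by \eqref{eq splitting}, because $G_{w-1}\simeq0$. Hence $\varepsilon_w\circ j_w$ is an equivalence, and $\alpha\colon\fib(\varepsilon_w)\to X_w$ is a complement. The algebra $X\cell F\alpha$ is an $(r+1)$-stage by Lemma \ref{lemm stage}, and $\varepsilon$ extends over it by Proposition \ref{prop extend}.

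This completes the induction, and we pass to the colimit as in Remark \ref{rema colimit}.
\end{proof}

\section{Quotients by higher powers}\label{sect higher}

Here, we prove the corresponding statement for the remaining exponents.

\begin{theo}\label{theo higher}
For $q\geq3$, the module $F/v^q$ admits the structure of an $F$-algebra whose unit is the quotient map.
\end{theo}

\subsection{The obstruction groups}
Let $X$ be an $r$-stage for $F/v^q$ and put $w=q(r+1)$. By Lemma \ref{lemm stage}(1) and \eqref{eq splitting}, the fiber of $j_w$ is given by a class
\begin{equation}\label{eq theta}
\theta\in\pi_{2r-1}(F/v^q)_w\cong\bigoplus_{qr<2k\leq w}v^{w-2k}\cdot\pi_{2r-1}G_{2k}.
\end{equation}
It satisfies $j_*\theta=0$, and $X$ has a complement if $\theta=0$. For $q\geq4$ the group \eqref{eq theta} is zero, since $G_{2k}$ is $k$-connective and $k>2r$. For $q=3$, we have the following.

\begin{lemm}\label{lemm cube group}
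Let $q=3$. A non-zero element of the group \eqref{eq theta} is of the form $v^i\zeta^k$ with $0\leq i<3$.
\end{lemm}
\begin{proof}
The integers $k$ that occur satisfy $2k\geq3r+1$. Hence $k\geq2$ and $2r-1\leq(4k-5)/3$.

Let $p$ be odd. For $j\geq1$, the generators $\xi^j\zeta$ and $\beta\xi^j\zeta$ of $H_*(G;\F_p)$ have weight $2p^j$ and degree at least $2p^j-2\geq\frac43p^j$. The remaining generator $\zeta$ is exterior. So $H_*(G_{2k};\F_p)$ vanishes in degrees below $1+\frac43(k-1)=(4k-1)/3$, and $\pi_{2r-1}G_{2k}$ vanishes $p$-locally.

At the prime $2$, we use Mahowald's isomorphism of modules over the Steenrod algebra \cite{Mah,BP}
\[
H^*(G_{2k};\F_2)\cong\Sigma^k\mathcal A/\mathcal A\{\chi(Sq^i)\mid i>\lfloor k/2\rfloor\}.
\]
It shows that the bottom class $G_{2k}\to\Sigma^k\F_2$ is surjective on mod $2$ cohomology, and bijective in degrees $\leq k+\lfloor k/2\rfloor$. This map is therefore a $2$-local isomorphism on homotopy groups in degrees $<k+\lfloor k/2\rfloor$. That range includes $2r-1$, since $(4k-5)/3<(3k-1)/2$.

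Thus $\pi_{2r-1}G_{2k}=0$ unless $k=2r-1$. In that case the group has order $2$, and it is generated by $\zeta^k$, whose mod $2$ Hurewicz image is non-zero.
\end{proof}

These groups are non-zero for $r=3,4,5$. To show that $\theta$ vanishes nonetheless, we construct an $F$-algebra in which $v^3=0$ and all the classes of Lemma \ref{lemm cube group} survive.

\subsection{A test algebra for cubes}
We work over $\F_2$, so there are no signs, and $[a,b]=ab+ba$. Bidegrees are written as (degree, weight).

\begin{cons}\label{cons dga}
Let $c$, $x$ and $t$ have bidegrees $(1,2)$, $(0,1)$ and $(-2,-3)$, and consider the $\F_2[c]$-algebra
\[
J=\F_2[c]\langle x,t\rangle/(xt+tx+c^2t^2).
\]
This is an Ore extension of $\F_2[c,t]$, so it has the $\F_2[c]$-basis $t^ax^b$. It is finite dimensional in each bidegree, and $t^2$ and $x^2$ are central. Define $\F_2[c]$-linear derivations $\delta$ and $h$ of $J$, of bidegrees $(-1,0)$ and $(1,1)$, by
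\[
\delta x=ctx^2,\qquad\delta t=ctxt=ct^2x+c^3t^3,\qquad hx=c,\qquad ht=0 .
\]
They respect the relation: $\delta$ takes both $xt+tx$ and $c^2t^2$ to $c^5t^4$, and $h$ takes both to $0$. From $\delta(t^2)=c^3t^4$ and $\delta(x^2)=c^3t^2x^2$, one finds $\delta^2x=c^2t^2x^3$ and $\delta^2t=c^2t^3x^2$. Checking on $x$ and $t$, we obtain the identities of derivations
\begin{equation}\label{eq identities}
\delta^2=[tx^3,-],\qquad[\delta,h]=[x,-],\qquad h^2=0 .
\end{equation}

Let $Y$ be the algebra of $2\times2$ matrices over $J$, where the matrix units $e_{12}$ and $e_{21}$ have bidegrees $(1,3)$ and $(-1,-3)$. We identify $J$ with the scalar matrices, and let $\delta$ and $h$ act on entries. Put
\[
D=\begin{pmatrix}0&t\\x^3&cxt\end{pmatrix}.
\]
This element has bidegree $(-1,0)$. Using $\delta(x^3)=cxtx^3$ and $\delta(xt)=ct^2x^2+cxtxt$, one computes
\begin{equation}\label{eq MC}
\delta D+D^2=tx^3 .
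\end{equation}
The derivation $d=\delta+[D,-]$ therefore satisfies $d^2=\delta^2+[\delta D+D^2,-]=0$. We regard the differential graded algebra $(Y,d)$ as a graded $E_1$-ring.
\end{cons}

\begin{prop}\label{prop test}
The ring $Y$ admits an $F$-algebra structure for which the images of the classes $v^i\zeta^k$, with $0\leq i<3$ and $k\geq0$, form an $\F_2$-basis of $\pi_*Y$.
\end{prop}
\begin{proof}
Put $z=x+hD$, an element of bidegree $(0,1)$. By \eqref{eq identities} and \eqref{eq MC},
\begin{equation}\label{eq cocycle}
[d,h]=[z,-],\qquad dz=\delta x+h(\delta D+D^2)=0,\qquad hz=c .
\end{equation}

Modulo $c$, the algebra $J$ is $\F_2[x,t]$, and $d$ is the commutator with $te_{12}+x^3e_{21}$. It sends $ae_{11}+be_{22}$ to $(a+b)(te_{12}+x^3e_{21})$, and $ae_{12}+be_{21}$ to the scalar $ax^3+bt$. Thus the homology of $Y/c$ has the basis $1,x,x^2$, and these classes lift to the cycles $1,z,z^2$. Since $Y$ is free over $\F_2[c]$ and its $c$-adic filtration is finite in each bidegree, the classes $z^ic^k$ with $0\leq i<3$ form a basis of $\pi_*Y$.

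The first two equations in \eqref{eq cocycle} say that the element $z$ and the derivation $h$ form a Hochschild cocycle of bidegree $(0,1)$. Explicitly, $Y$ is equivalent as a bimodule to the cone of $\Omega\to Y\ot_{\F_2}Y$, where $\Omega$ is the kernel of the multiplication. Bimodule maps out of $\Omega$ are derivations. The map $y\ot y'\mapsto yzy'$ restricts on $\Omega$ to $[z,-]$, and $h$ is a nullhomotopy of this restriction.

We obtain a bimodule map $Y(1)\to Y$, that is, a class $\tilde z$ of degree $0$ and weight $1$ in the center of the graded $E_1$-ring $Y$. The center is an $E_2$-ring over which $Y$ is an algebra \cite[Section 5.3.1]{HA}. Restricting along the $E_2$-map from $F$ classified by $\tilde z$ makes $Y$ an $F$-algebra, in which $v$ maps to $z$.

It remains to find the image of $\zeta$. View elements of the center as natural endomorphisms of the identity functor on $Y$-modules. The Eckmann--Hilton path from $ab$ to $ba$, evaluated at a module $M$, is the naturality homotopy of $a$ with respect to the morphism $b_M$. For $a=\tilde z$ and the endomorphism of $M=Y$ given by a cycle $y$, this homotopy is the chain $hy$, with boundary $zy+yz$. The class $\zeta$ is the loop obtained by taking $a=b=\tilde z$. Its image is therefore $hz=c$.
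\end{proof}

\begin{proof}[Proof of Theorem \ref{theo higher}]
For $q\geq4$ every stage has a complement, and Remark \ref{rema colimit} applies.

For $q=3$, we construct inductively an $r$-stage $X$ with a map of $F$-algebras $g\colon X\to Y$. Proposition \ref{prop test} gives $\pi_0Y_3=0$, so there is such a map on $F\cell Fv^3$. Suppose that $X$ and $g$ are given. The composite $g\circ j$ extends the unit of $Y$. By Lemma \ref{lemm cube group} and Proposition \ref{prop test}, it is injective on the group \eqref{eq theta} and surjective on all homotopy groups. Since $j_*\theta=0$, injectivity gives $\theta=0$, so there is a complement $\alpha\in\pi_{2r}X_w$. By surjectivity, $g_*\alpha=g_*j_*\gamma$ for some $\gamma\in\pi_{2r}(F/v^3)_w$. Then $\alpha'=\alpha-j_*\gamma$ is again a complement, and $g_*\alpha'=0$. Hence $g$ extends over the $(r+1)$-stage $X\cell F\alpha'$. We conclude by Remark \ref{rema colimit}.
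\end{proof}

\section{Moore spectra and roots up to nilpotents}\label{sect applications}

\subsection{Base change from the universal example}
We pass from degree $0$ to other even degrees by shearing, as in \cite{ABM}. For every integer $e$, there is an $E_2$-monoidal autoequivalence of graded spectra that replaces $M_w$ by $\Sigma^{2ew}M_w$; see \cite{Rot} and \cite[Section 3]{ABM}.

\begin{theo}[Theorem \ref{intro main}]\label{theo main}
Let $R$ be an $E_2$-ring, let $v\in\pi_{2e}R$ with $e\in\Z$, and let $q\geq2$. Then $R/v^q$ admits the structure of an $R$-algebra whose unit is the quotient map.
\end{theo}
\begin{proof}
Consider the functor $U(M)=\bigoplus_w\Sigma^{2ew}M_w$ from graded spectra to spectra. It is shearing followed by forgetting the grading, so it is $E_2$-monoidal and preserves colimits. Thus $U(F)$ is the free $E_2$-ring on a class of degree $2e$, and $U$ takes $F$-algebras to $U(F)$-algebras. The class $v$ determines an $E_2$-map $U(F)\to R$. By Theorems \ref{theo square} and \ref{theo higher},
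\[
U(F/v^q)\ot_{U(F)}R
\]
is an $R$-algebra. Its underlying module is the cofiber of $v^q\colon\Sigma^{2eq}R\to R$, and its unit is the quotient map.
\end{proof}

For $q=2$, the retraction used in the proof has a further consequence.

\begin{prop}\label{prop module}
In the situation of Theorem \ref{theo main}, the $R$-module structure on $R/v$ extends to a module structure over the $E_1$-ring $R/v^2$.
\end{prop}
\begin{proof}
The ring map $\varepsilon$ of Theorem \ref{theo square} makes $G$ a module over $F/v^2$. Since $G_1\simeq0$, the $F$-module map $F\to G$ factors through $F/v$. The resulting map $F/v\to G$ is left inverse to the equivalence $G\to F/v$ of \eqref{eq splitting}, so it is an equivalence. Now apply $U$, and extend scalars along the ring map $U(F/v^2)\to R/v^2$. The result is an $R/v^2$-module with underlying $R$-module $U(G)\ot_{U(F)}R\simeq R/v$.
\end{proof}

\subsection{Moore spectra}

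\begin{theo}\label{theo moore}
For $n\geq2$, the spectrum $\sph/n$ admits an $E_1$-ring structure if and only if $p^2\mid n$ for every prime $p\mid n$.
\end{theo}
\begin{proof}
Write $n=\prod_{p\mid n}p^{q_p}$, so that $\sph/n\simeq\prod_{p\mid n}\sph/p^{q_p}$. If every $q_p$ is at least $2$, each factor is an $E_1$-ring by Theorem \ref{theo main} with $R=\sph$ and $v=p$. Hence so is the product.

Suppose that $\sph/n$ is an $E_1$-ring and that $q_p=1$ for some $p$. Localizing at $p$ gives an $E_1$-structure on $\sph/p$. Its unit is non-zero in $\pi_0(\sph/p)=\Z/p$, so up to a self-equivalence it is the inclusion of the bottom cell. This contradicts the fact that $\sph/p$ has no $A_p$-structure \cite{AT}, \cite[Section 3]{Ang}.
\end{proof}

\subsection{Roots up to nilpotents}

\begin{corr}\label{corr roots}
Let $R$ be an $E_2$-ring and let $a\in\pi_{mk}R$, where $m>0$ and $k\geq0$ is even. For every $q\geq2$, there is an $R$-algebra with homotopy ring $\pi_*(R)[z]/(z^m-a)^q$, where $z$ has degree $k$.
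\end{corr}
\begin{proof}
Let $\sph[\sigma_k]$ be the polynomial $E_2$-ring of \cite[Section 3]{ABM}, whose underlying $E_1$-ring is free on a class of degree $k$. The $E_2$-ring $P=R\ot\sph[\sigma_k]$ has $\pi_*P\cong\pi_*(R)[z]$. The class $f=z^m-a$ has even degree, so $P/f^q$ is a $P$-algebra by Theorem \ref{theo main}. It is an $R$-algebra by restriction. Since $f$ is monic, multiplication by $f^q$ is injective on $\pi_*P$. The ring map $\pi_*P\to\pi_*(P/f^q)$ is therefore surjective, with kernel generated by $f^q$.
\end{proof}

\begin{thebibliography}{GKRW}

\bibitem[Ang]{Ang} V.~Angeltveit, \emph{Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. \textbf{12} (2008), 987--1032.

\bibitem[AT]{AT} S.~Araki and H.~Toda, \emph{Multiplicative structures in mod $q$ cohomology theories~I}, Osaka J. Math. \textbf{2} (1965), 71--115.

\bibitem[ABM]{ABM} C.~Ausoni, H.~\"O.~Bay{\i}nd{\i}r and T.~Moulinos, \emph{Adjunction of roots, algebraic $K$-theory and chromatic redshift}, Compos. Math. \textbf{162} (2026), 999--1045. Section numbers refer to arXiv:2211.16929.

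\bibitem[BM]{BM} M.~Basterra and M.~A.~Mandell, \emph{Homology of $E_n$ ring spectra and iterated THH}, Algebr. Geom. Topol. \textbf{11} (2011), 939--981.

\bibitem[Bha]{Bha} P.~Bhattacharya, \emph{Higher associativity of Moore spectra}, Adv. Math. \textbf{402} (2022), 108319.

\bibitem[BP]{BP} E.~H.~Brown and F.~P.~Peterson, \emph{On the stable decomposition of $\Omega^2S^{r+2}$}, Trans. Amer. Math. Soc. \textbf{243} (1978), 287--298.

\bibitem[Bur]{Bur} R.~Burklund, \emph{Multiplicative structures on Moore spectra}, arXiv:2203.14787.

\bibitem[CLM]{CLM} F.~R.~Cohen, T.~J.~Lada and J.~P.~May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. \textbf{533}, Springer, 1976.

\bibitem[GKRW]{GKRW} S.~Galatius, A.~Kupers and O.~Randal-Williams, \emph{Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[HW]{HW} J.~Hahn and D.~Wilson, \emph{Quotients of even rings}, arXiv:1809.04723.

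\bibitem[Lur1]{Rot} J.~Lurie, \emph{Rotation invariance in algebraic $K$-theory}, preprint, 2015.

\bibitem[Lur2]{HA} J.~Lurie, \emph{Higher algebra}, 2017.

\bibitem[Mah]{Mah} M.~Mahowald, \emph{A new infinite family in ${}_2\pi_*^s$}, Topology \textbf{16} (1977), 249--256.

\bibitem[Oka]{Oka} S.~Oka, \emph{Multiplications on the Moore spectrum}, Mem. Fac. Sci. Kyushu Univ. Ser.~A \textbf{38} (1984), 257--276.

\bibitem[Wil]{Wil} S.~V.~Willumsgaard, \emph{Obstructions for associativity in stable homotopy theory}, preprint.

\end{thebibliography}

\end{document}
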